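# One Tree for Rooted k-Connectivity: Approximating Restricted Group SNDP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an undirected graph with edge costs, a root and an integer k, we construct a single weighted tree with the following property. For every set S of terminals, the weight of the subtree joining S to the root is within a factor poly(k, log n) of the minimum cost of k-connecting S to the root. This holds for both edge- and vertex-connectivity. It gives a poly(k, log n, log q)-approximation for Restricted Group SNDP with q groups, for which no non-trivial approximation was known when k ≥ 3. It also gives new bounds for online single-source vertex-connectivity and for protected single-sink buy-at-bulk.

## 1. Introduction

Let G = (V,E) be a simple undirected graph on n vertices, with rational edge costs c ≥ 0 and a root r. A *k-route* for a vertex t is a set of k disjoint t–r paths. All our results hold whether "disjoint" means edge-disjoint or internally vertex-disjoint.

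In **Restricted Group SNDP** we are given q ≥ 2 groups of vertices, with requirements k₁,…,k_q ≤ k. We want a cheapest subgraph in which, for each i, some vertex of group i has a kᵢ-route.

### Previous results

- For k = 1 this is Group Steiner Tree. It has an O(log n log q)-approximation on trees [9], and hence a polylogarithmic approximation in general.
- The case k = 2 was studied by Khandekar, Kortsarz and Nutov [12] and by Gupta, Krishnaswamy and Ravi [11], culminating in an Õ(log⁴ n)-approximation for edge-connectivity.
- Chalermsook, Das, Even, Laekhanukit and Vaz [2] gave an O(log n log q)-approximation in time n^{f(k,w)} on graphs of treewidth w. They record that for k ≥ 3 in general graphs no non-trivial approximation is known, and no polylogarithmic one even with bicriteria guarantees or subexponential time. They ask for which k a polylogarithmic approximation exists.
- The *relaxed* problem lets the paths end at different vertices of a group. For edge-connectivity, Chen, Laekhanukit, Liao and Zhang [6] approximated it within poly(k, log n, log q), following [3]. Their solutions need not k-connect any single vertex of a group.

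To my knowledge, the restricted problem has remained open even for k = 3.

### New results

Fix k, and write *route* for k-route. Let K ⊆ V∖{r} be a set of *terminals*, each of which has a route in G. For S ⊆ K, let opt(S) be the minimum cost of a subgraph containing a route for every t ∈ S. In a rooted tree T, let T[S] be the set of edges on the paths from S to the root.

**Theorem 1.** A Las Vegas algorithm computes, in expected polynomial time, a rooted tree T with leaf set K and a subgraph H_e ⊆ G for each edge e of T. With w(e) = c(H_e), they satisfy:

(a) For each t ∈ K, the union of the graphs H_e over e ∈ T[{t}] contains a route for t.

(b) For all S ⊆ K simultaneously,

$$\mathrm{opt}(S)\le w(T[S])\le \Gamma\cdot \mathrm{opt}(S),\qquad \Gamma=O(k^{11}\log^{10}n).$$

**Theorem 2.** Restricted Group SNDP with edge costs has a randomized polynomial-time O(k¹² log¹¹ n log q)-approximation, with k part of the input.

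The ratio is therefore polylogarithmic whenever k is. As explained in [2, §1.2], under standard complexity assumptions a factor k^{Ω(1)} is unavoidable, and the version with *vertex* costs is Label-Cover hard already for k = 2. I have not optimized the exponents, and the earlier polylogarithmic bounds for k ≤ 2 are better.

Theorem 1 has two further consequences.

**Corollary 3 (universal and online solutions).** One can fix a route for every terminal in advance so that, for every S, the union of the routes of S costs at most Γ·opt(S). Hence online single-source vertex-connectivity network design, with requirements at most k, has a kΓ-competitive algorithm.

For general k, the previous online result was the bicriteria algorithm of Naor, Panigrahi and Singh [17], which provides connectivity only k/(2+ε). Long, Mahabadi and Tarnawski [14] recently handled arbitrary demand pairs, but only for requirements at most 2 or for augmenting a k-connected graph by one.

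**Corollary 4 (protected buy-at-bulk).** Suppose each terminal t sends an integer demand d_t along every path of its route, and an edge e with load x costs c_e·f(x). The routes of Corollary 3 are an O(Γ)-approximation, simultaneously for all demands and all concave nondecreasing f with f(0) = 0.

Polylogarithmic ratios were known for k = 2; see [1, 11]. For fixed k ≥ 3 and general f, the best ratio I know of is 2^{O(√log n)}, which also covers non-uniform costs [5].

### The idea

The starting point is the pruning method of Chekuri and Korula [4]. They merge clusters in logarithmically many tiers along cheap cycles. They then 2-connect a whole chain of clusters to the root by paying only for its two end terminals.

We extend this to every k. Terminals that are cheaply k-connected to a common set of k vertices can be merged in tiers, keeping only O(k²) "ends". Once these ends are k-connected to the root, so are all the others (Section 2).

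To decide what to merge without knowing S, we add randomly priced shortcuts to the root and group terminals by the shortcuts they use (Section 3). This is a min-cost-flow version of the random shifts of Miller, Peng and Xu [16]. The main new step is to prove that *every* set that is cheap to connect meets few groups (Section 4).

We also use uncrossing and terminal-to-terminal connections in the style of [5, 7, 18], region growing [13], and the device of retaining well-padded points and repeating on the rest [10, 15]. For k = 1, Theorem 1 is the metric universal Steiner tree problem (see [10]), a relative of probabilistic tree embedding [8].

## 2. Closure and merging

### Normalization

It suffices to treat vertex-disjoint paths, with no terminal adjacent to r.

- In the vertex version, subdivide each edge at r and put its cost on one half.
- In the edge version, replace each edge e = uv by two new vertices (u,e) and (v,e), joined at cost c_e. For each v, make v and all vertices (v,e) a zero-cost clique.

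In both cases, map a subgraph back by keeping e when its cost-carrying copy is present. Routes correspond at equal cost, and the new graph has O(n²) vertices. From now on G denotes the new graph and n its number of vertices. We may assume k ≤ n. Put L = ⌈log₂ n⌉ + 2.

### Closure

Let H be a subgraph, regarded as having vertex set V. For U ⊆ V, let N(U) be the set of vertices outside U with an H-neighbour in U, and let N[U] = U ∪ N(U). Call U **small** in H if r ∉ N[U] and |N(U)| < k. Define

$$\mathrm{cl}_H(A)=\{v:\text{ every small set containing } v \text{ meets } A\}.$$

Directly from the definition, A ⊆ cl_H(A), the operator cl_H is idempotent, and cl_H(A) is monotone in both A and H.

**Fan property.** A terminal t ∉ A lies in cl_H(A) if and only if H has k paths from t to A ∪ {r}, any two of which share only t and possibly r.

To see this, join every vertex of A∖{r} to r. The small sets of the new graph are exactly the small sets of H that miss A, so Menger's theorem applies. In particular, membership can be tested by max-flow, and t has a route in H exactly when t ∈ cl_H(∅).

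**Lemma 5 (few ends).** Suppose X ⊆ cl_H(C ∪ A).

(a) Every inclusion-minimal J ⊆ X with X ⊆ cl_H(C ∪ J) has |J| ≤ 2k|A|.

(b) If X ∩ cl_H(C) = ∅, then X is covered by at most 2k|A| small sets that miss C.

*Proof.* Call I ⊆ X *independent* if each t ∈ I lies in a small set missing C ∪ (I∖{t}).

In (a), J is independent by minimality and idempotence. In (b), take an inclusion-minimal cover of X by small sets missing C. From each set choose a point of X that no other set covers. These points are independent. So it suffices to prove |I| ≤ 2k|A| for independent I.

For t ∈ I, choose a small set U_t ∋ t missing C ∪ (I∖{t}), minimizing first |N(U_t)| and then |U_t|. Since t ∈ cl_H(C ∪ A), the set U_t meets A.

For any sets U and W,

$$N(U\setminus N[W])\subseteq (N(U)\setminus W)\cup(N(W)\cap U).$$

Adding this to the symmetric inclusion gives

$$|N(U\setminus N[W])|+|N(W\setminus N[U])|\le |N(U)|+|N(W)|.$$

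Suppose s, t ∈ I are distinct, with s ∉ N(U_t) and t ∉ N(U_s). Then t ∈ U_t∖N[U_s] and s ∈ U_s∖N[U_t]. By the inequality, one of these two sets has no more neighbours than the set it came from. It is then small, so by minimality it equals that set. Hence U_s ∩ U_t = ∅.

Now suppose a vertex lies in p of the sets U_t. For each pair s, t of their indices, s ∈ N(U_t) or t ∈ N(U_s). Thus p(p−1)/2 ≤ p(k−1), and p ≤ 2k−1. Every U_t meets A, so |I| ≤ (2k−1)|A|. ∎

**Lemma 6 (merging in tiers).** Let |A| ≤ k. Let R₁,…,R_p, with p ≤ n, be sets of at most 2k² terminals each. Suppose each of these terminals t comes with a subgraph Q(t) of cost at most ρ such that t ∈ cl_{Q(t)}(A). In polynomial time we can find R ⊆ ⋃Rᵢ and subgraphs H₁,…,H_p with

$$|R|\le 2k|A|,\qquad R_i\subseteq \mathrm{cl}_{H_i}(R),\qquad c(H_i)\le 4k^2L\rho .$$

If Rᵢ is empty, we may take Hᵢ to be empty.

*Proof.* To *shrink* a set X of at most 4k² of these terminals, form Q = ⋃_{t∈X} Q(t), which costs at most 4k²ρ. Then replace X by a minimal J ⊆ X with X ⊆ cl_Q(J). Lemma 5(a), with C = ∅, gives |J| ≤ 2k|A| ≤ 2k².

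First shrink each Rᵢ. In each later tier, pair up the current sets, leaving at most one unpaired, and shrink the union of each pair. After at most L tiers in total, one set R remains.

Let Hᵢ be the union of the graphs Q used for Rᵢ and its successors. There are at most L of them. Monotonicity and idempotence give Rᵢ ⊆ cl_{Hᵢ}(R). ∎

## 3. The construction

Write opt(t) for opt({t}). A terminal with opt(t) = 0 is attached directly to the root of T, with a zero-cost route as its subgraph. Assume from now on that opt(t) > 0 for all terminals.

Put j(t) = ⌊log₂(opt(t)/n)⌋. Let j* be the least integer with 2^{j*} > max_t opt(t). We use the integer *scales* from min_t j(t) to j*. Their number is polynomial in the input size. Set

$$\varepsilon=\frac1{16kL},\qquad M=\lceil \varepsilon^{-1}\ln(8knL)\rceil=O(k\log^2 n).$$

### Random shortcuts

For each scale j, form G_j from G as follows. For every terminal v, add k new paths of length two from v to r. These are the *shortcuts anchored at v*.

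Each shortcut b independently draws a geometric variable ξ_b, with Pr[ξ_b ≥ i] = (1−ε)^i for i = 0,1,…. Its total cost is (2M − min(ξ_b, M))·2^j.

Let g_j(t) be the minimum cost of a route for t in G_j. Using the shortcuts anchored at t shows that

$$g_j(t)\le 2kM\,2^j. \tag{1}$$

Fix a cheapest route. Let B_j(t) be the set of shortcuts it uses, so |B_j(t)| ≤ k. Let Q_j(t) be its part in G. By the fan property,

$$t\in \mathrm{cl}_{Q_j(t)}(\text{anchors of }B_j(t)). \tag{2}$$

Every shortcut costs at least 2^j, so

$$B_j(t)=\emptyset\quad\text{whenever }2^j>\mathrm{opt}(t). \tag{3}$$

Call t **stable at scale j** if, for every b ∈ B_j(t), each route for t in G_j − b costs at least g_j(t) + 2^j. Call t **good** if it is stable at every scale j ≥ j(t). Both properties can be tested by min-cost flow.

**Lemma 7.** Each terminal is good with probability at least 3/4.

*Proof.* Fix t and j. The probability that some ξ_b exceeds M is at most kn·e^{−εM} ≤ 1/(8L).

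Consider the untruncated costs (2M − ξ_b)2^j. Let D_b be the minimum cost of a route for t avoiding b, minus the minimum cost of one using b. Call b a *near-tie* if 0 ≤ D_b < 2^j. If no ξ_b exceeds M and t is unstable, then some b is a near-tie.

Fix all variables except ξ_b. If either minimum is infinite, b is not a near-tie. Otherwise D_b = 2^j(ξ_b − τ) for a constant τ. Then b is a near-tie exactly when ξ_b = ⌈τ⌉, and every cheapest route uses b when ξ_b > ⌈τ⌉. For every integer i we have Pr[ξ_b = i] ≤ 2ε·Pr[ξ_b > i]. Therefore

$$\sum_b\Pr[b\text{ is a near-tie}]\le 2\varepsilon\sum_b\Pr[\text{every cheapest route uses }b]\le 2\varepsilon k=\frac1{8L}.$$

So t is unstable at scale j with probability at most 1/(4L). By (3), it can be unstable at no more than L scales j ≥ j(t). ∎

### The tree on the good terminals

For each j, partition the good terminals with j(t) ≤ j according to the sequence

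$$(B_j(t),B_{j+1}(t),\dots,B_{j^*}(t)).$$

The classes are the **j-clusters**. The *label* of a j-cluster is the common value of B_j(t) on it.

There is one j*-cluster, with empty label, and it is the root of the tree. The children of a j-cluster X are the (j−1)-clusters contained in X, together with one leaf for each t ∈ X with j(t) = j.

We assign representative sets bottom-up. A leaf t has Rep(t) = {t}. For a j-cluster X, apply Lemma 6 to the representative sets of its children. Take A to be the anchors of its label and Q(t) = Q_j(t); the hypotheses hold by (1) and (2). This defines Rep(X), and a graph H_e for the edge e from X to each child X′, such that

$$\mathrm{Rep}(X')\subseteq \mathrm{cl}_{H_e}(\mathrm{Rep}(X)),\qquad w(e)\le \beta\,2^j,\qquad \beta:=8k^3ML=O(k^4\log^3n). \tag{4}$$

A cluster with empty label has no representatives, so the edge to its parent has weight zero. The root also has no representatives. Applying (4) along the path from a leaf t shows that t ∈ cl(∅) in the union of the graphs on that path. This proves Theorem 1(a) for the good terminals.

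## 4. Cheap sets meet few clusters

This section is deterministic. It uses only the stability of good terminals.

**Proposition 8.** Let S be a set of good terminals, and suppose opt(S)/n < 2^j ≤ opt(S). Then S meets at most O(k⁷ log⁵ n)·opt(S)/2^j of the j-clusters.

We cut an optimal solution into pieces inside which closure is cheap. Stability then provides a few small sets that separate different clusters within a piece. Finally we show that a few small sets can distinguish only a few terminals.

### 4.1 Decomposing a solution

Let H ⊆ G and λ > 0. Delete the edges of H that cost more than λ, and start with the remaining edges as one *piece*. Write V(P) for the set of endpoints of an edge set P. As long as some piece has a partition into edge sets P₁, P₂ that violates

$$\min(c(P_1),c(P_2))\le \lambda\,|V(P_1)\cap V(P_2)|, \tag{5}$$

replace it by P₁ and P₂. At the end, (5) holds for every partition of every piece. This procedure is used only in the analysis.

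A *portal* is r, an endpoint of a deleted edge, or a vertex lying in more than one piece. Let A_P be the set of portals in V(P).

**Lemma 9.** We have Σ_P |A_P| ≤ 1 + (2 + 4 log₂ n)·c(H)/λ. If a terminal t ∈ V(P) has a route in H, then A_P ≠ ∅ and t ∈ cl_P(A_P).

*Proof.* Initially the sum is at most 1 + 2c(H)/λ. A split increases it by at most 2|V(P₁) ∩ V(P₂)|, which is less than 2·min(c(P₁),c(P₂))/λ. Pay for this by charging 2c_e/λ to each edge e on the side with fewer edges. Each edge is charged at most log₂|E| ≤ 2 log₂ n times.

The second claim is immediate if t is a portal. Otherwise follow each path of its route up to the first portal. These initial segments lie in P, and the fan property applies. ∎

### 4.2 Closure inside a piece is cheap

**Lemma 10.** Let P be a piece. Let G′ be one of the graphs Gᵢ, possibly with one shortcut removed, and let g(·) denote minimum route cost in G′. If C is a set of terminals and a terminal t lies in cl_P(C), then

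$$g(t)\le \max_{s\in C}g(s)+12k\lambda\ln n,$$

where the maximum over the empty set is 0.

*Proof.* Assume t ∉ C. The value g(t) is the minimum cost of a flow of value k from t to r, with capacity one at all other vertices. By LP duality there are vertex lengths y_v ≥ 0, with y_t = y_r = 0, such that

$$g(t)=k\,d(r)-\sum_v y_v .$$

Here d(v) is the distance from t to v using edge costs and vertex lengths, not counting y_v itself.

For 0 < θ < d(r), partition the vertices into

$$U_\theta=\{v:d(v)+y_v\le\theta\},\quad Z_\theta=\{v:d(v)\le\theta<d(v)+y_v\},\quad Y_\theta=\{v:\theta<d(v)\}.$$

Then t ∈ U_θ and r ∈ Y_θ. An edge *crosses at θ* if it joins U_θ to Y_θ. It can cross in only one orientation, and d(v) ≤ d(u) + y_u + c_{uv}. Hence each edge e crosses on a set of values θ of measure at most c_e.

Put a(θ) = max(0, k − |Z_θ|). Since ∫|Z_θ| dθ ≤ Σ y_v,

$$g(t)\le\int_0^{d(r)}a(\theta)\,d\theta .$$

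Let θ₀ be the minimum of d(r) and the numbers d(s) + y_s for s ∈ C. We split the integral at θ₀.

*Above θ₀.* If θ₀ < d(r), one fixed s ∈ C lies in U_θ for all θ > θ₀. Fix a cheapest route for s. At least a(θ) of its paths avoid Z_θ, and each of these contains a crossing edge. So this part of the integral is at most g(s).

*Below θ₀.* For any θ ∈ (0, d(r)), let m(θ) be the number of edges of P that cross at θ. Define

$$F(\theta)=\int_0^\theta m,\qquad \bar F(\theta)=\int_\theta^{d(r)}m .$$

Now fix θ < θ₀. The set U_θ misses C ∪ {r}. The fan in P from t to C ∪ {r} therefore shows that a(θ) ≤ m(θ).

Let P₁ be the set of edges of P with an endpoint in U_θ, and let P₂ be the rest. Three facts hold.

- Edges of P that cross before θ lie in P₁. So F(θ) ≤ c(P₁).
- Edges of P that cross after θ lie in P₂ or cross at θ. Each costs at most λ, so F̄(θ) ≤ c(P₂) + λm(θ).
- A vertex of V(P₁) ∩ V(P₂) lies in Z_θ or is the Y_θ-end of a crossing edge of P. So there are at most |Z_θ| + m(θ) such vertices.

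By (5), the number x = min(F(θ), F̄(θ))/λ is at most |Z_θ| + 2m(θ). If a(θ) > 0, then 1 + x ≤ k + 2m(θ). Since a ≤ min(k,m), it follows that a(1+x) ≤ 3km. Thus, for all θ < θ₀,

$$a\le 3k\lambda\left(\frac{m}{\lambda+F}+\frac{m}{\lambda+\bar F}\right).$$

Almost everywhere, F has derivative m and F̄ has derivative −m. Both are at most c(P) ≤ λ|E|. Each fraction therefore integrates to at most ln(1+|E|) ≤ 2 ln n. This part of the integral is at most 12kλ ln n. ∎

### 4.3 A few small sets distinguish few terminals

A set *separates* two vertices if it contains exactly one of them.

**Lemma 11.** Let X ⊆ cl_P(A). Let 𝒰 be a family of small sets of P such that any two vertices of X are separated by a member of 𝒰. Then |X| ≤ 2k|𝒰| + |A| + 1.

*Proof.* Let Z be the union of the sets N(U) for U ∈ 𝒰. Then |Z| ≤ k|𝒰| and r ∉ Z. Each component of P − Z is contained in, or disjoint from, each U ∈ 𝒰. So the vertices of X∖Z lie in distinct components.

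At most |A| + 1 of these components meet A ∪ {r}. Let 𝒟 be the family of the remaining ones. Each D ∈ 𝒟 contains a point of cl_P(A) and misses A, so it is not small. Since N(D) ⊆ Z, we have r ∉ N[D]. Hence |N(D)| ≥ k.

We claim that every nonempty 𝒟′ ⊆ 𝒟 satisfies

$$\Big|\bigcup_{D\in\mathcal D'}N(D)\Big|\ge|\mathcal D'|+k-1 .$$

This holds when |𝒟′| = 1. Otherwise some U ∈ 𝒰 splits 𝒟′ into two nonempty families, 𝒟₁ inside U and 𝒟₂ outside U. The components in 𝒟₂ miss N[U], so they have no neighbour in U. Every common neighbour of the two families therefore lies in N(U), and there are at most k−1 of these. By induction, the union has size at least

$$(|\mathcal D_1|+k-1)+(|\mathcal D_2|+k-1)-(k-1)=|\mathcal D'|+k-1.$$

The claim gives |𝒟| ≤ |Z|. Hence |X| ≤ |X ∩ Z| + |𝒟| + |A| + 1 ≤ 2|Z| + |A| + 1. ∎

### 4.4 Proof of Proposition 8

Decompose an optimal solution H for S, with

$$\lambda=\frac{2^j}{48k\ln n}.$$

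The additive term in Lemma 10 is then 2^j/4. Fix a piece P that contains a terminal of S. Write S_P = S ∩ V(P) and A = A_P. By Lemma 9, A ≠ ∅ and S_P ⊆ cl_P(A). All closures and small sets below refer to P.

Every t ∈ S has j(t) ≤ j, so it is stable at all scales i ≥ j. By (3), only scales with 2^i ≤ opt(S) can distinguish terminals of S. There are at most L such scales i ≥ j.

Fix one of them and put δ = 2^i. Define the *level* of t to be ⌊4gᵢ(t)/δ⌋. By (1), there are at most 9kM levels. Let X_h be the set of terminals of S_P at level h. For each h we choose small sets of two kinds.

**Separating distant levels.** Let C_h be the set of terminals of S_P at level at most h−2, and suppose it is nonempty. If some t ∈ X_h lay in cl(C_h), Lemma 10 would give

$$g_i(t)<(h-1)\delta/4+\delta/4=h\delta/4,$$

a contradiction. So by Lemma 5(b), X_h is covered by at most 2k|A| small sets that miss C_h.

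**Separating nearby levels.** For a shortcut b, put

$$X_{h,b}=\{t\in X_h:b\in B_i(t)\},\qquad C_{h,b}=\{s\in S_P:\mathrm{level}(s)\le h+1,\ b\notin B_i(s)\}.$$

Each s ∈ C_{h,b} has a route in Gᵢ − b of cost less than (h+2)δ/4. Suppose some t ∈ X_{h,b} lay in cl(C_{h,b}). By Lemma 10, it would have a route in Gᵢ − b of cost at most

$$(h+3)\delta/4<g_i(t)+\delta.$$

This contradicts stability. So X_{h,b} misses cl(C_{h,b}).

By Lemma 5(a), choose one set J ⊆ X_h, the same for all b, with X_h ⊆ cl(J) and |J| ≤ 2k|A|. Since J∖X_{h,b} ⊆ C_{h,b},

$$X_{h,b}\subseteq \mathrm{cl}\big(C_{h,b}\cup(J\cap X_{h,b})\big).$$

Lemma 5(b) now covers X_{h,b} by at most 2k|J ∩ X_{h,b}| small sets that miss C_{h,b}. Each member of J uses at most k shortcuts. Summing over all b gives at most 2k·k·|J| ≤ 4k³|A| sets.

**Counting.** Let 𝒰 consist of all the sets chosen, over all scales i and levels h. Then

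$$|\mathcal U|\le L\cdot 9kM\cdot 6k^3|A|.$$

Let s, t ∈ S_P lie in different j-clusters. Then Bᵢ(s) ≠ Bᵢ(t) at one of our scales i. If their levels at that scale differ by at least two, a set of the first kind separates them. Otherwise, after exchanging names if necessary, there is some b ∈ Bᵢ(t)∖Bᵢ(s). With h the level of t, we have t ∈ X_{h,b} and s ∈ C_{h,b}. So a set of the second kind separates them.

Apply Lemma 11 to one terminal of S_P from each j-cluster that meets S_P. The number of these clusters is

$$O(k^5ML|A_P|)=O(k^6\log^3n)\,|A_P|.$$

By Lemma 9 and 2^j ≤ opt(S),

$$\sum_P|A_P|=O(k\log^2n)\cdot\mathrm{opt}(S)/2^j.$$

A terminal of S that lies in no piece is an endpoint of a deleted edge, and there are at most 2·opt(S)/λ of those. Adding these bounds proves the proposition. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** Let S be a nonempty set of good terminals. We bound the weight of its subtree using (4), classifying each edge by its lower endpoint.

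- *Leaves.* The edge above t weighs at most β2^{j(t)} ≤ β·opt(S)/n. These edges contribute at most β·opt(S).
- *j-clusters with 2^j ≤ opt(S)/n.* There are at most n per scale, and the edge above each weighs at most β2^{j+1}. The geometric sum is at most 4β·opt(S).
- *j-clusters with 2^j > opt(S).* Those that meet S have empty labels by (3), and contribute zero.
- *The remaining scales.* There are at most L of them. By Proposition 8, each contributes O(βk⁷ log⁵ n)·opt(S).

The total is O(k¹¹ log⁹ n)·opt(S), for all sets S of good terminals at once.

By Lemma 7 and Markov's inequality, at least half of the terminals are good with probability at least 1/2. Resample until this happens, build the tree on the good terminals, and repeat with the remaining terminals. This produces O(log n) trees in expected polynomial time. Identify their roots to obtain T.

Part (a) was proved in Section 3, and it implies opt(S) ≤ w(T[S]). For the upper bound in (b), split S among the O(log n) trees and use the monotonicity of opt. ∎

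**Proof of Theorem 2.** Treat each requirement κ ≤ k separately. Apply Theorem 1 with connectivity κ, taking as terminals all vertices that have a κ-route in G. Restrict each group of requirement κ to these terminals.

By Theorem 1(b), the vertices chosen by an optimal solution give a group Steiner tree in T of weight at most Γ·OPT. Garg, Konjevod and Ravi [9] give a randomized O(log N log q)-approximation for Group Steiner Tree on trees, where N ≤ n is the largest group size. Run it on T, and buy H_e for every selected edge e. By Theorem 1(a), every group of requirement κ then contains a vertex with a κ-route.

Summing over κ, the cost is O(kΓ log n log q)·OPT. ∎

**Proof of Corollary 3.** For each t, fix a route inside the graph given by Theorem 1(a). The routes of S together cost at most w(T[S]) ≤ Γ·opt(S). For the online problem, precompute these routes for every requirement κ ≤ k. When a terminal arrives, buy the route for its requirement. Each of the k requirement classes costs at most Γ·OPT. ∎

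**Proof of Corollary 4.** On the integers from 0 to Σd_t, the function f is a nonnegative combination of the functions min(x,m) with m ≥ 1. So it suffices to treat f(x) = min(x,m).

Put each terminal t in a random set S independently, with probability 1 − exp(−d_t/m). In any routing, an edge of load x lies on a route of S with probability 1 − exp(−x/m). This probability lies between (1 − 1/e)·f(x)/m and f(x)/m.

Applying the upper bound to an optimal routing gives m·E[opt(S)] ≤ OPT. Applying the lower bound to our routing, together with Corollary 3, shows that its cost is at most

$$\frac{e}{e-1}\,m\,\Gamma\,\mathbb E[\mathrm{opt}(S)]\le\frac{e}{e-1}\,\Gamma\cdot\mathrm{OPT}.\qquad∎$$
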